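\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Qla}{\overline{\mathbb{Q}}_\ell}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\mer}{\mathrm{mer}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Gal}{Gal}
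\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\spe}{sp}

\title{Tubes around tame CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate supercuspidal representations from Yu's construction in the middle intersection cohomology of moduli spaces of local shtukas, together with their Weil action. Takaya found such classes around unramified CM points of length zero in local Shimura varieties. We treat every tamely ramified CM point: the cocharacter need not be minuscule, the vertex need not be hyperspecial, the Yu datum may have several steps, and the local field may have either characteristic. The proof builds a tube around the CM point by solving two Lang equations over period rings, and shows that its reduction carries a nondegenerate quadratic sheaf.
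\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Main results}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $G$ be a connected reductive $F$-group. The parameter $\varphi^\FS_\pi$ of Fargues--Scholze \cite{FS} is built from Hecke operators $T_{-\mu}$, whose stalks $i_b^*T_{-\mu}i_{1!}(\pi)$ are computed by moduli spaces of local shtukas. One would like to evaluate them on the supercuspidal representations of Yu \cite{Yu01}. The trace formula of \cite{HKW22} sees only Euler characteristics and forgets the Weil action. When $G$ is tame and $p$ does not divide the order of the Weyl group, Cotner--Feng \cite{CF26} compute $\varphi_\pi^\FS$ on inertia, and on the whole Weil group for many non-singular $\pi$. Actual cohomology classes have been produced by special affinoids. For Lubin--Tate spaces, this was done in the unramified case in \cite{BW16}, in the totally tamely ramified case in \cite{IT20} and \cite{Tok20}, and in a partially ramified case in \cite{Oni26}.

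For general groups, the closest result is due to Takaya \cite[Theorem 1]{Tak26b}. There $F$ is $p$-adic, and $\pi$ and $\pi_b$ come from a generic representation $\rho$ of $M(F)_x$ by one step of Yu's construction along a common twisted Levi subgroup $G \supset M \subset G_b$. The triple $(M,\mu,x)$ is required to be unramified and of length zero. In particular $x$ is hyperspecial and $\mu$ is minuscule, and for split $G$ only one $M$ is allowed for each $x$ and $\{\mu\}$. The conclusion is that $H^0(i_b^*T_{-\mu}i_{1!}(\pi))$ contains $\pi_b \boxtimes \xi_E$ for an undetermined character $\xi_E$ of the Weil group of the field of definition of $\mu$.

We remove these hypotheses and compute the Weil action. Let $M \subset G$ be any tame elliptic twisted Levi subgroup, put $Z = Z_M^\circ$, and let $x$ be a rational point of the reduced building of $M$. Let $\rho$ be an irreducible representation of $M(F)_x$ that is generic of positive depth, in one or several steps (Definition \ref{def:generic}). For $b \in Z(\breve F)$, the twisted Yu construction of \cite{FKS23} and \cite{Tak26a} gives representations $\pi$ of $G(F)$ and $\pi_b$ of $G_b(F)$. We assume that they are irreducible, as they are when $\rho$ comes from a cuspidal Yu datum. They may be singular.

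Let $\{\mu\}$ be any conjugacy class of cocharacters of $G$, with reflex field $E_0$. Put
\[
 \Omega = \{ \mu \in X_*(Z) \cap \{\mu\} \mid \mu \text{ maps to } [b] \text{ in } X_*(Z)_{\Gal(\ov F/F)} = B(Z) \}.
\]
For $\mu \in \Omega$, let $E_\mu$ be its field of definition. As $\mu$ is central in $M$, the Hecke operator $T_{-\mu}$ for the group $M$ sends $\tau = \cInd_{M(F)_x}^{M(F)}\rho$ to $\tau \boxtimes \xi_{\rho,\mu}$. Here $\xi_{\rho,\mu}$ is the character of $W_{E_\mu}$ obtained from the central character of $\rho$ by class field theory.

\begin{thm2}\label{thm:main}
The representation $H^0(i_b^*T_{-\mu}i_{1!}(\pi))$ of $G_b(F) \times W_{E_0}$ has the direct summand
\[
 \pi_b \boxtimes \bigoplus_{\mu \in \Omega/W_{E_0}} \Ind_{W_{E_\mu}}^{W_{E_0}} (\xi_{\rho,\mu}\, \delta_\mu).
\]
Here $\delta_\mu$ is a tame character with $\delta_\mu^4 = 1$, given by quadratic Gauss sums, which depends on $\rho$ only through its generic datum. If no weight is ramified symmetric (for example, if $Z$ is unramified or $p = 2$), then
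\begin{equation}\label{eq:delta}
 \delta_\mu(\sigma) = \prod_{O \textup{ symmetric}} (-1)^{\deg(\sigma) d_O/f_O}.
\end{equation}
In particular, $\varphi^\FS_\pi = \varphi^\FS_{\pi_b}$ for every $b \in Z(\breve F)$.
\end{thm2}

The orbits of weights $O$ and the integers $d_O$ and $f_O$ are defined in Section \ref{ssec:data}. The character $\xi_{\rho,\mu}$ is the one anticipated in \cite[Section 2.3]{Tak26b}, and $\delta_\mu$ is a necessary correction. For the unramified CM point of the Lubin--Tate space of height $h$, it sends Frobenius to $(-1)^{h-1}$, in agreement with \cite{BW16}. When $M$ is a torus, every $\{\mu\}$ meets $X_*(Z)$. If moreover $\mu$ is minuscule, then $|\Omega|$ is the whole multiplicity predicted by the Kottwitz conjecture.

We do not determine the complement of this summand. One expects it to come from the Hecke operators of $M$ for noncentral cocharacters, and one expects $\varphi_\pi^\FS$ to be the transfer of $\varphi_\tau^\FS$. We prove neither statement, and we do not revisit the depth-zero transfer of \cite{Tak26b}.

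\subsection{Tubes and their reductions}

The construction in \cite{Tak26b} starts from the universal deformation of a prismatic display, which needs a reductive integral model and a minuscule cocharacter. We work instead at infinite level, where a CM point is an element $t$ of $Z$ with coordinates in a period ring. Our tube consists of points of the form $h_y^{-1} t h_x$. Here $h_x$ lies in Yu's group for $G$ with respect to the order of vanishing at the uniformizer, and $h_y$ lies in Yu's group for $G_b$ with respect to Gauss norms on an annulus.

Let $\cl M$ be the infinite-level space of local shtukas bounded by $\{\mu\}$, let $d$ be its dimension, and let $\kappa_x$ and $\kappa_y$ be the twisted Heisenberg--Weil representations for $G$ and $G_b$.

\begin{thm2}\label{thm:tube}
To each CM point $t$ are attached a proper subspace $\ov U \subset \cl M$, a subspace $U \subset \ov U$ that is open in $\cl M$, an open pro-$p$ subgroup $J^+ \subset G(F) \times G_b(F)$, and an Artin--Schreier cover $\ms W$ of a commutative unipotent group of dimension $d$. The map
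\[
 R\Gamma_c(U,\Qla)^{J^+} \to R\Gamma(\ov U,\Qla)^{J^+}
\]
is identified with $R\Gamma_c(\ms W,\Qla) \to R\Gamma(\ms W,\Qla)$. On the part with the generic central character it is an isomorphism, and both sides are $\kappa_x^\vee \otimes \kappa_y \otimes \delta_\mu(-\frac d2)[-d]$.
\end{thm2}

Passing from Theorem \ref{thm:tube} to Theorem \ref{thm:main} by comparing cohomology with and without supports is an idea of Mieda \cite{Mie16}, also used in \cite{Tak26b}. The cohomology of $\ms W$ is computed by the standard differencing argument for quadratic sheaves (see \cite{Dat08} and \cite{Tkc23}).

\subsection*{The structure of the paper}

Section \ref{sec:groups} defines Yu's groups over normed algebras. The tubes are constructed in Section \ref{sec:tubes} and their reductions in Section \ref{sec:reduction}. Section \ref{sec:cohomology} computes the cohomology of the reductions, and Section \ref{sec:summary} deduces the two theorems.

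\subsection*{Notation}

Let $\varpi$ be a uniformizer of $F$, let $k = \bb F_q$ be the residue field, and let $v$ be the valuation with $v(\varpi)=1$. Let $C$ be a completed algebraic closure of $F$ and let $\Gamma$ be the absolute Galois group. A geometric Frobenius element of $W_F$ has degree $1$. We fix $\ell \ne p$, a square root of $q$ in $\Qla$, and a nontrivial character $\psi$ of $k$.

We write $W(R)$ for the $O_F$-Witt vectors of a perfect ring $R$, which means $R[[\varpi]]$ in equal characteristic. The $q$-Frobenius of $W(R)$ and of $\breve F$ is $\varphi$. Varieties over $\ov k$ are replaced by their perfections, and all $v$-sheaves are over $\Spd C$. We put ${}^gh = ghg^{-1}$ and $M_\ad = M/Z_G$. Our conventions for Hecke operators are those of \cite{Tak26b}.

\section{Yu's groups over normed algebras}\label{sec:groups}

In this section, we define Yu's groups with coefficients in a normed algebra and collect what we need about their representations.

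\subsection{Generic data}\label{ssec:data}

Fix twisted Levi subgroups $M = G^0 \subsetneq \cdots \subsetneq G^n = G$, with $n \geq 1$, that split over a tame extension. Assume that $Z/Z_G^\circ$ is anisotropic. Choose a tame maximal torus $T \subset M$ whose apartment contains $x$ (see \cite[Section 2]{Yu01}). Let $L/F$ be a tame Galois extension that splits $T$ and has a uniformizer $\varpi_L$ which is a root of $\varpi$.

Let $\mf n_i$ be the sum of the root spaces of $G^{i+1}$ outside $G^i$. Thus $\mf g = \mf m \oplus \mf n$ with $\mf n = \bigoplus \mf n_i$. Put $H_0 = 1$, $H_n = G$, and $H_i = G^i_\der$ for $0<i<n$. Derived subgroups are used in a similar way in \cite{Fin21}.

\begin{defi}
A \emph{generic datum} consists of the sequence $(G^i)$, the point $x$, rational numbers $0<r_0<\cdots<r_{n-1}$, and an $M$-invariant $X \in \mf m^*(F)$ such that for each $i$:
\begin{enumerate}
\item $v(X(d\alpha^\vee)) = -r_i$ for every root $\alpha$ in $\mf n_i$;
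\item the restriction of $X$ to $\mf t \cap \mf h_{i+1}$ has depth at least $-r_i$.
\end{enumerate}
\end{defi}

We fix such a datum and extend $X$ by zero on $\mf n$. We also fix $b \in Z(\breve F)$ and $\mu \in \Omega$, and we put $\theta = \Ad(b) \circ \varphi$ and $E = E_\mu$. Let $y$ be the image of $x$ in the building of $G_b$. Both $x$ and $y$ lie in the set $\bb A$ of inertia-fixed points of $x + X_*(Z)_{\bb Q}$, and $M_\ad(F)_x$ fixes $\bb A$ pointwise.

For $w \in \bb A$, let $v_w$ be the Moy--Prasad valuation on $\mf g_{\breve L}$. Split it by a basis made of root vectors and a basis of $\mf t$ adapted to the flag $(\mf t \cap \mf h_i)$. The \emph{level} of a basis vector $e$ is the least $i$ with $e \in \mf h_{i+1}$. Let $\nu_w$ be the valuation split by the same basis, with
\[
 \nu_w(e) = v_w(e) - r_i \quad (e \in \mf m \text{ of level } i), \qquad \nu_w(e) = v_w(e) - r_i/2 \quad (e \in \mf n_i).
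\]
It does not depend on the basis, and it descends to $\breve{\mf g} = \mf g_{\breve F}$. On $\mf m$ it does not depend on $w$. On $\mf n$ it is self-dual for the symplectic form $\omega(u,u') = X([u,u'])$, by (1). By (2), $v(X(u)) \geq \nu_w(u)$.

Choose an $\breve F$-basis of $\breve{\mf g}$ that splits every $\nu_w$, and whose members lie in $\breve{\mf t}$ or in the span of one inertia orbit of roots. Let $\cl E$ be the set of its multiples by $\varpi^{\bb Z}$. Every element of $\breve{\mf g} \otimes W(R)[1/\varpi]$ is then uniquely a sum $\sum_{e \in \cl E} [c_e]e$.

By a \emph{weight} we mean a character of $Z_{G^i}^\circ$ occurring in $\mf n_i$, for some $i$. An orbit $O$ of $\Gamma \times \{\pm1\}$ on weights, or on roots, is \emph{symmetric} if it is a single $\Gamma$-orbit. It is \emph{ramified symmetric} if each of its members is sent to its negative by an element of inertia. Let $k_O$ be the residue field of the field of definition of a member of $O$, and put
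\[
 f_O = [k_O : k], \qquad d_O = \sum_{\alpha \text{ over } O} \max(\langle \alpha,\mu\rangle,0), \qquad d = \sum_O d_O.
\]
If $O$ is asymmetric, then $d_O$ is even, since the norm of $\mu$ is central in $G$.

By tameness, there is a Galois-equivariant family of elements $\lambda_a \in O_L$, indexed by the weights, with $\lambda_a + \lambda_{-a} = 1$. We take $\lambda_a = 1/2$ if $p \neq 2$. The form
\[
 \beta_0(u,u') = \sum_a \lambda_a\, \omega(u_a,u'_{-a})
\]
on $\mf n$ is $F$-rational and $M$-invariant, and $\beta_0(u,u') - \beta_0(u',u) = \omega(u,u')$.

\subsection{Logarithmic coordinates}

\begin{lem}
There is an $F$-morphism $\log \colon G \to \mf g$ with $\log(1) = 0$ and differential the identity, which is equivariant for conjugation by $T$, maps $H_i$ into $\mf h_i$, and is integral for every Chevalley model $\cl G$ of $(G,T)$ over $O_L$.
\end{lem}

\begin{proof}
Let $I$ be the augmentation ideal of $\cl G$. The closures of the $H_i$ are smooth and the torus is diagonalizable. So $I \to I/I^2$ has an equivariant section that sends the annihilator of each $\mf h_i$ into the ideal of $H_i$. This defines $\log$ over $L$. The Chevalley models are conjugate under $T_\ad(L)$, so $\log$ is integral for all of them. Now average over $\Gal(L/F)$, using an element of $O_L$ of trace $1$.
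\end{proof}

Let $\exp$ be the formal inverse of $\log$. A \emph{normed algebra} is an $\breve F$-algebra $\cl R$ that is complete for a power-multiplicative norm extending that of $\breve F$. We write norms additively. Fix a self-dual representation $\cl V$ of $\cl G$ that is a closed immersion. A lift of $w$ to the enlarged apartment defines a valuation $v_w$ on $\mathrm{End}(\cl V)$. An integral $T$-equivariant power series is integral for every $v_w$. Hence $\exp$ and $\log$ are inverse bijections between $\{u \in \breve{\mf g} \otimes \cl R \mid v_w(u)>0\}$ and $\{g \in G(\cl R) \mid v_w(g-1)>0\}$. Put
\[
 \cl J_w(\cl R) = \exp \{ u \in \breve{\mf g} \otimes \cl R \mid \nu_w(u) \geq 0 \}.
\]
For $j \in \cl J_w(\cl R)$, let $u(j) \in \mathrm{gr}^0_{\nu_w}(\breve{\mf n} \otimes \cl R)$ be the class of the $\mf n$-component of $\log j$.

\begin{lem}\label{lem:heis}
The set $\cl J_w(\cl R)$ is a group normalized by $M_\ad(F)_x$. There is a regular function $\zeta$ on $G$, defined over $F$ and invariant under conjugation by $T$, such that
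\[
 (u,\zeta) \colon \cl J_w(\cl R) \to \mathrm{gr}^0_{\nu_w}(\breve{\mf n} \otimes \cl R) \times \mathrm{gr}^0\cl R
\]
is an $M_\ad(F)_x$-equivariant homomorphism for the law
\[
 (u,z)(u',z') = (u+u',\,z+z'+\beta_0(u,u')).
\]
On $M$ we have $\zeta = X \circ \log$.
\end{lem}

\begin{proof}
Consider the power series that express the group law, inversion, and conjugation by $\gamma \in M_\ad(F)_x$ in the chart $\log$. They are $v_w$-integral and $Z$-equivariant, and they preserve each $\mf h_i$. So every monomial in a coordinate of level $i$ contains a variable of level at least $i$. Invariance under $Z^\circ_{G^i}$ gives more:
\begin{equation}\label{eq:monomial}
\parbox{0.85\textwidth}{a monomial in an $\mf m$-coordinate of level $i$ contains an $\mf m$-variable of level at least $i$, or two $\mf n$-variables of level at least $i$.}
\end{equation}
Therefore these series are $\nu_w$-integral. Their nonlinear terms have positive valuation, except for quadratic terms $\mf n_i \times \mf n_i \to \mf m$. This proves the first claim and shows that $u$ is a homomorphism.

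Let $B$ be the bilinear term of the group law. Then $X \circ B - \beta_0$ is a symmetric $T$-invariant form on $\mf n$. A $Z$-invariant quadratic form on $\mf n$ has no square terms, so it is determined by its polarization, even if $p=2$. Let $q_0$ be the one with polarization $X \circ B - \beta_0$, and put $\zeta = (X - q_0) \circ \log$. Then $(u,\zeta)$ is a homomorphism. Modulo terms of positive valuation, $\zeta \circ \Ad(\gamma) - \zeta$ is a $Z$-invariant quadratic form in $u$. It is additive because $\beta_0$ is $M$-invariant, so it vanishes.
\end{proof}

\subsection{Heisenberg--Weil representations}

Put $J_x = \cl J_x(\breve F)^\varphi \subset G(F)$ and $J_y = \cl J_y(\breve F)^\theta \subset G_b(F)$. These groups have the same intersection with $M(F)$. Write
\[
 \ms n_{w,i} = \mathrm{gr}^i_{\nu_w}\breve{\mf n}, \qquad \ms V_x = \ms n_{x,0}^\varphi, \qquad \ms V_y = \ms n_{y,0}^\theta.
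\]
By Lemma \ref{lem:heis}, $J_x$ maps onto the Heisenberg group $\ms V_x \times k$. Let $\kappa_x$ be the irreducible representation of this group with central character $\psi$. We extend it to $J_x \rtimes M_\ad(F)_x$ as follows.

If $p \neq 2$, take the Weil representation twisted by the product of the sign characters $\epsilon_x^{G^{i+1}/G^i}$ of \cite[Theorem 3.4]{FKS23}. If no weight is ramified symmetric, which is automatic for $p=2$, then \cite[Section 2]{Tak26a} constructs the twisted representation directly for all $p$. It is a tensor product of representations $\kappa_{x,O}$ over the orbits of weights, and by \cite[Theorem 2.27]{Tak26a}
\begin{equation}\label{eq:unitary}
 \tr \kappa_{x,O}(\gamma) = |\ms V_{x,O}^\gamma|^{1/2} \cdot
 \begin{cases} 1 & (O \text{ asymmetric}), \\ (-1)^{\dim_{k_O} \ms V_{x,O}/\ms V_{x,O}^\gamma} & (O \text{ symmetric}). \end{cases}
\end{equation}
We define $\kappa_y$ in the same way.

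\begin{defi}\label{def:generic}
An irreducible smooth representation $\rho$ of $M(F)_x$ is \emph{generic} for our datum if $M(F) \cap J_x$ acts on it by $\psi \circ \zeta$. Then $\kappa_x \otimes \rho$ descends to $K = J_xM(F)_x$, where $J_x$ acts on the first factor and $M(F)_x$ acts on both. Likewise $\kappa_y \otimes \rho$ descends to $K_b = J_yM(F)_x$. We put
\[
 \pi = \cInd_K^{G(F)}(\kappa_x \otimes \rho), \qquad \pi_b = \cInd_{K_b}^{G_b(F)}(\kappa_y \otimes \rho).
\]
\end{defi}

\begin{rmk}
For $n=1$, we have $J_x = G(F)_{x,r_0,r_0/2}$, and these are the transfers of \cite[Section 2.1]{Tak26b}. In general, take a Yu datum with depth-zero part $\rho_0$ and characters $\phi_0,\dots,\phi_{n-1}$ represented by generic elements $X_i$. Suppose that, for $0<i<n$, $\phi_i$ is trivial on $H_i(F)_{x,0+}$ and $X_i$ vanishes on $\mf h_i$. Put $X = \sum X_i$ and $\rho = \rho_0 \otimes \prod \phi_i$. Then $K$ is Yu's group and $\kappa_x \otimes \rho$ is the twisted Yu type, as one sees on $M(F)_x$ and on the intersections of Yu's groups $J^{i}$ with $H_i(F)$. The supposition holds when $p$ does not divide the order of the Weyl group (see \cite[Section 3.5]{Kal19}). In that case Yu's construction is exhaustive \cite{Fin21}.
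\end{rmk}

\begin{lem}\label{lem:signs}
Suppose $p \neq 2$. Let $\gamma \in T_\ad(F)$ have finite order prime to $p$, and let $d(\gamma)$ be the sum of $d_O$ over the orbits $O$ of roots with $\alpha(\gamma) \neq 1$. Then
\[
 \tr \kappa_x^\vee(\gamma) \cdot \tr \kappa_y(\gamma) = (-1)^{d(\gamma)}\, |\ms V_x^\gamma|^{1/2} |\ms V_y^\gamma|^{1/2}.
\]
\end{lem}

\begin{proof}
By G\'erardin's formula \cite[Corollary 4.8.1]{Ger77}, the untwisted Weil representation has trace $(-1)^l \epsilon_{\sharp,x}(\gamma) |\ms V_x^\gamma|^{1/2}$. Here $l$ counts the unramified symmetric orbits of roots with $\alpha(\gamma) \neq 1$ and $\ms V_{x,O} \neq 0$. By \cite[Definition 3.1, Theorem 3.4]{FKS23}, the twist is $\epsilon_{\sharp,x}\epsilon_\flat\epsilon_f$. The character $\epsilon_\flat$ depends only on root data, so it is the same for $G$ and $G_b$. The sign $\epsilon_f(\gamma)$ is the product of the toral invariants $f_{(G,T)}(\alpha)$ over the ramified symmetric orbits with $\alpha(\gamma) \neq 1$.

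For symmetric $\alpha$ in $\mf n_i$ and $0 \neq e \in \mf g_\alpha(F_\alpha)$, write $[e,\ov e] = \lambda\, d\alpha^\vee$. Then $f_{(G,T)}(\alpha)$ is the class of $\lambda$ in $F_{\pm\alpha}^\times/\Nm F_\alpha^\times$. Suppose that $\alpha$ is unramified, and let $e_\alpha$ be the ramification index of $F_\alpha/F$. Since $v(\lambda) = 2v_x(e)$, we have $\ms V_{x,O} \neq 0$ exactly when $f_{(G,T)}(\alpha) = (-1)^{e_\alpha r_i}$. So the sign to be computed is the product of $f_{(G,T)}(\alpha)f_{(G_b,T)}(\alpha)$ over all symmetric orbits with $\alpha(\gamma) \neq 1$.

The torus $T$ acts on the root spaces in $O$ through $T_O = \mathrm{Res}_{F_{\pm\alpha}/F}F_\alpha^1$. Twisting by $b$ multiplies $\lambda$ by the image of $b$ in $B(T_O) = F_{\pm\alpha}^\times/\Nm F_\alpha^\times$. Under $B(T_O) = X_*(T_O)_\Gamma = \bb Z/2$, this image is $\sum_{\alpha \in O/\pm1} \langle\alpha,\mu\rangle \equiv d_O$. Since $d_O$ is even for asymmetric $O$, the lemma follows.
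\end{proof}

\section{Tubes around CM points}\label{sec:tubes}

In this section, we construct the closed tube $\ov U$. We prove that it is proper and find its stabilizer in $K \times K_b \times W_{E_0}$.

\subsection{Period rings and CM points}

Fix compatible rational powers of an element $\varpi^\flat \in C^\flat$ whose untilts include $\varpi$ and $\varpi_L$. Let $S = \Spa(R,R^+)$ be affinoid perfectoid over $C^\flat$. Let $v$ be the spectral valuation of $R$, with $v(\varpi^\flat)=1$. For rational $s>0$, put
\[
 v_s\Bigl(\sum [c_i]\varpi^i\Bigr) = \min_i\, (s\,v(c_i)+i).
\]
Then $v_s \circ \varphi = v_{qs}$. Let $A_s \subset W(R)$ be the ring of series with $s\,v(c_i)+i \to \infty$. Let $B_1$ be the completion of $A_1[1/\varpi]$ for $v_1$, and let $B_{[1,q]}$ be the completion of $A_q[1/\varpi]$ for $\min(v_1,v_q)$. The Fargues--Fontaine curve is obtained from the annulus $\Spa B_{[1,q]}$ by gluing its two boundary circles along $\varphi$.

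Put $\eta = \varpi/[\varpi^\flat]$ and $\eta_L = \varpi_L/[\varpi_L^\flat]$. The leg is the divisor $\eta = 1$ on the circle $s=1$. Its translate $\varphi^{-1}(\eta)=1$ lies on the circle $s=q$. The superscript $\mer$ means that we invert $\varpi$, $1-\eta$ and $1-\varphi^{-1}(\eta)$. An element is \emph{regular} if it has no pole along these two divisors.

Let $\widehat B_1$ and $\widehat B_{[1,q]}$ be the completions of $B_1[(1-\eta)^{-1}]$ and $B_{[1,q]}[(1-\eta)^{-1}]$ for $v_1$ and $\min(v_1,v_q)$. They are the rings of functions on the complement of the residue disc of the leg. They are normed algebras, and so is $W(R)[1/\varpi]$ with its $\varpi$-adic valuation.

The set $\cl M(S)$ consists of the $g \in G(B_{[1,q]}^\mer)$ with $g = b\varphi(g)$ in $G(B_1^\mer)$ whose relative position at the leg is bounded by $-\mu$. This is a partially proper locally spatial diamond (\cite[Lecture 23]{SW20}, \cite[IX.3]{FS}). An element $(j,j') \in G(F) \times G_b(F)$ acts by $g \mapsto j'gj^{-1}$. On the open locus $\cl M^\circ$ where the position is exactly $-\mu$, the intersection complex is $\IC = \Qla(\frac d2)[d]$.

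A \emph{CM point} of type $\mu$ is a $C$-point $t$ of the same space for $(Z,b,\mu)$. Since $\mu \in \Omega$, such points exist, and they form a $Z(F)$-torsor. Fix one and put
\[
 m = \Nm_{\breve L/\breve F}\, \mu(1-\eta_L), \qquad m_\infty = \Nm_{\breve L/\breve F}\, \mu(1-\eta_L^{-1}).
\]
Then $tm$ is regular on the circle $s=1$, and $t\,m_\infty\varphi^{-1}(m)$ is regular on the annulus. Over $C$, a unit on the annulus has a dominant monomial, by the theory of Newton polygons \cite{FF18}. So for each character $\chi$ of $Z$,
\begin{equation}\label{eq:factor}
 \chi(t) = [c]\varpi_L^j(1+\epsilon)\cdot\chi(m_\infty)^{-1}\chi(\varphi^{-1}(m))^{-1}, \qquad v_1(\epsilon),\, v_q(\epsilon)>0.
\end{equation}
For $s \in [1,q]$, define $w_s \in \bb A$ by $\alpha(w_s - y) = v_s(\alpha(t))$. With respect to $v_s$, the map $\Ad(t)$ carries $\nu_{w_s}$ to $\nu_y$. By \eqref{eq:factor}, for $e \in \cl E$ we can write
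\begin{equation}\label{eq:ie}
 \nu_{w_s}(e) = l_es + i_e \qquad (1 \leq s \leq q).
\end{equation}

\subsection{Construction of the tubes}

Let $\cl J_x^\circ \subset \cl J_x(W(R)[1/\varpi])$ be the subgroup on which $(u,\zeta)$ takes values in $(\ms n_{x,0} \otimes R^\circ) \times R^\circ$. We define $v$-sheaves of groups by
\begin{align*}
 \cl H &= \{ j \in G(A_1^\mer) \cap \cl J_x^\circ \mid {}^tj \in \cl J_y(\widehat B_1) \}, \\
 \cl A &= \{ j \in \cl H \mid j \text{ is regular} \}, \qquad \cl A' = \{ j \in \cl H \mid {}^tj \text{ is regular} \}, \\
 \cl X &= \{ h \in G(A_q^\mer) \cap \cl J_x^\circ \mid h \text{ is regular at } \eta = 1 \}, \\
 \cl Y &= G(B_{[1,q]}[(1-\eta)^{-1}]) \cap \cl J_y(\widehat B_{[1,q]}), \\
 \cl C &= \{ h \in \cl X \mid {}^th \in \cl Y \}, \qquad \cl D = \cl A \cap \cl A'.
\end{align*}
We have $m \equiv 1 \bmod \varpi_L$ and $v_1(\alpha(m))=0$ for all $\alpha$, so $\cl A' = {}^m\cl A$. For $h \in \cl C$ we have $h \in \cl A$ and $\varphi(h) \in \cl A'$, because ${}^t\varphi(h) = \theta({}^th)$.

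For $e \in \cl E$ with $\nu_x(e) \geq 0$, put
\[
 \gamma_e = \begin{cases} -\nu_{w_1}(e) & (\nu_x(e)>0), \\ \max(0,-\nu_{w_1}(e)) & (\nu_x(e)=0), \end{cases}
 \qquad \gamma'_e = \max(\gamma_e,\, -\nu_{w_q}(e)/q).
\]

\begin{lem}\label{lem:polydisc}
The map $\log$ identifies $\cl A$ with the set of sums $\sum_{\nu_x(e) \geq 0}[c_e]e$ such that $v(c_e) - \gamma_e$ is nonnegative and tends to infinity. It identifies $\cl C$ with the conjugate by $\varphi^{-1}(m)$ of the same set for $\gamma_e'$. It identifies $\cl D$ with $\log \cl A \cap \log \cl A'$.
\end{lem}

\begin{proof}
The definitions give these conditions on $\log j$. Conversely, let $u$ be a sum of the first kind. The coordinates of $\exp u$ are series whose terms lie in $\varpi^{-N}A_1$ for a fixed $N$ and tend to zero, both $\varpi$-adically and for $v_1$. So $\exp u$ is regular and lies in $\cl H$; the integrality of $\zeta$ follows from $v_1(\zeta(\exp u)) \geq 0$. The argument for $\cl C$ is the same, using also $v_q$. The last claim holds because $\log$ is injective on $\cl H$.
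\end{proof}

\begin{defi}
Let $\cl N \subset \cl A \times \cl A' \times \cl X \times \cl Y$ be the sheaf of $(a,a',h_x,h_y)$ with
\begin{equation}\label{eq:lang}
 h_x\varphi(h_x)^{-1} = aa', \qquad h_y\theta(h_y)^{-1} = {}^t(aa').
\end{equation}
The \emph{closed tube} $\ov U = \ov U(t)$ is the image of $\cl N \to \cl M$, $(a,a',h_x,h_y) \mapsto g = h_y^{-1}th_x$.
\end{defi}

Indeed, \eqref{eq:lang} gives $g = b\varphi(g)$. It also gives
\[
 g = \theta(h_y)^{-1}({}^ta')^{-1} \cdot t \cdot a^{-1}h_x,
\]
where the factors on both sides of $t$ are regular at the leg. So $\ov U \subset \cl M^\circ$. The group $\cl C \times \cl D$ acts on $\cl N$ by
\[
 (h,j)\cdot(a,a',h_x,h_y) = (haj^{-1},\ ja'\varphi(h)^{-1},\ hh_x,\ {}^th\,h_y).
\]
Two points with the same $g$ differ by a unique element of this group. Thus $\cl N \to \ov U$ is a $\cl C \times \cl D$-torsor.

\begin{prop}\label{prop:lang}
The projection $\cl N \to \cl A \times \cl A'$ is a torsor under $J_x \times J_y$.
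\end{prop}

\begin{proof}
Two solutions of \eqref{eq:lang} differ by elements fixed by $\varphi$ and $\theta$, that is, by a section of $\underline{J_x \times J_y}$. We show that solutions exist when $S$ is strictly totally disconnected.

By the proof of Lemma \ref{lem:heis}, we can solve \eqref{eq:lang} in the groups $\cl J$ by successive approximation, provided that the linearized equation can be solved without loss of valuation. Indeed, the first step leaves an error whose $\mf n$-part has positive valuation, the second leaves an error of positive valuation, and each later step doubles that valuation. The valuations $\nu_x$ and $\nu_y$ are split by $F$-bases of the Lie algebras of $G$ and $G_b$. So the linearized equation is the scalar equation $h - \varphi(h) = f$.

\emph{The equation for $h_x$.} The map $1-\varphi$ is onto on $W(R)$, so there is a solution in $\cl J_x(W(R)[1/\varpi])$. It lies in $\cl J_x^\circ$ because $R^\circ$ is integrally closed in $R$. Embed $G$ in a special linear group over $F$ so that $\cl J_x$ has integral entries. For a matrix over $W(R)$, let $v_{(i)}$ be the least valuation of the first $i+1$ Teichm\"uller coefficients of its entries. The matrix $\Phi = (aa')^{-1}$ has entries in $A_s$ for all $s<1$, so $v_{(i)}(\Phi) \geq -N(i+1)$ for some $N>0$. The equation $\varphi(h_x) = \Phi h_x$ gives
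\[
 q\,v_{(i)}(h_x) \geq \min_{j \leq i}\, \bigl(v_{(j)}(\Phi) + v_{(i-j)}(h_x)\bigr).
\]
By induction $v_{(i)}(h_x) \geq -N(i+1)$, so $h_x$ has entries in $A_s$ for small $s$. The same equation passes from $A_s$ to $A_{qs}$ as long as $s<1$. Applying it once more gives $h_x \in \cl X$.

\emph{The equation for $h_y$.} Let $f \in \widehat B_1$ with $v_1(f) \geq \lambda$. We need $h \in \widehat B_{[1,q]}$ with $v_1(h), v_q(h) \geq \lambda$ and $h - \varphi(h) = f$. It is enough to solve this modulo elements with $v_1 \geq \lambda+1$. Put $\phi = (1-\eta^{-1})^{-1}$, so that $\phi = 1+\eta^{-1}\phi$. Using this identity, we may assume that $f = [c]\varpi^i\phi^j$, where $v(c)+i \geq \lambda$ and either $i<\lambda$ or $j=0$.

If $i<\lambda$, then $v(c)>0$, and we take $h = \sum_{l \geq 0}\varphi^l(f)$. If $i \geq \lambda$, we take $h = [c']\varpi^i$ with $c' - c'^q = c$. Then $v(c') \geq (\lambda-i)/q$. The error is divisible by $\varpi^{i+1}$ and its coefficients have valuation at least $\lambda-i$, as required.

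This gives a solution $h_y \in \cl J_y(\widehat B_{[1,q]})$. Finally, $h_y = {}^t(aa')\theta(h_y)$ shows that $h_y$ extends meromorphically over the residue disc of the leg. So $h_y \in \cl Y$.
\end{proof}

\subsection{Properness and stabilizers}

\begin{prop}\label{prop:proper}
The tube $\ov U$ is proper over $\Spd C$ and closed in $\cl M$.
\end{prop}

\begin{proof}
Let $\cl A_N \subset \cl A$ be defined by $v(c_e) \geq -N-\nu_x(e)/q$ for all $e$. The decay condition of Lemma \ref{lem:polydisc} is then automatic. So $\cl A_N$ is a product of discs $S \mapsto R^\circ$, and it is proper. We move each $(a,a')$ into a fixed proper set by $\cl C \times \cl D$.

Take $N_0$ large. Divide $\log a$ by $(1-\eta)^{N_0}$ in $\log \cl A$. The remainder $\log a_1$ is a $W(R^\circ)$-linear combination of a fixed finite set of vectors. The element $a_1^{-1}a$ is trivial modulo $(1-\eta)^{N_0}$, so it lies in $\cl D$. Hence we may assume $a = a_1$.

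Next, write $a' = {}^m(a_2a_3)$, where $\log a_2$ is the part of $\log(m^{-1}a'm)$ with $\nu_x(e) < N_0$. Then $\log a_3$ involves only vectors $e$ with $\nu_x(e)$ large, and for these $\gamma'_e = -\nu_{w_q}(e)/q$. So $h = \varphi^{-1}({}^ma_3)$ lies in $\cl C$. Acting by $h$ gives the pair $(ha_1,{}^ma_2)$.

For a fixed large $N$, the elements $a_1$, $a_2$ and $\Ad(\varphi^{-1}(m))^{-1}(h)$ all lie in $\cl A_N$. By Proposition \ref{prop:lang}, $\ov U$ is therefore the image of a $J_x \times J_y$-torsor over $\cl A_N^3$. This torsor is proper and $\cl M$ is separated, so the claim follows.
\end{proof}

The construction of $\ov U(t)$ uses only the untilt of $S$, the $F$-groups $G$ and $G_b$ with the generic datum, and $t$. The elements $\varpi^\flat$, $\eta$ and $m$ serve only as coordinates. So $\sigma \ov U(t) = \ov U(\sigma t)$ for $\sigma \in W_{E_0}$. Also, conjugating the entries of $\cl N$ shows that $\gamma'\ov U(t)\gamma^{-1} = \ov U(\gamma't\gamma^{-1})$ for $\gamma,\gamma' \in M(F)_x$ with $\gamma'\gamma^{-1} \in Z(F)$. For $\sigma \in W_E$, define $z_\sigma \in Z(F)$ by $\sigma t = tz_\sigma$. Then $\ov U$ is stable under
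\[
 \cl S = (J_x \times J_y)\cdot\{(\gamma z_\sigma,\gamma,\sigma) \mid \gamma \in M(F)_x,\ \sigma \in W_E\} \subset K \times K_b \times W_{E_0}.
\]

\begin{prop}\label{prop:disjoint}
Let $t,t'$ be CM points of types $\mu,\mu' \in \Omega$, and let $j \in M(F)_x \subset G_b(F)$. If $j\ov U(t)$ meets $\ov U(t')$, then $\mu = \mu'$ and $t'^{-1}jt \in M(F) \cap J_x$. In particular, the translates of $\ov U$ indexed by $(K \times K_b \times W_{E_0})/\cl S$ are pairwise disjoint.
\end{prop}

\begin{proof}
At a common geometric point we have $jh_y^{-1}th_x = h_y'^{-1}t'h_x'$. Put $h = h_x'h_x^{-1}$ and $j_0 = t'^{-1}jt$. Then $h$ lies in $\cl J_x^\circ$ and is regular at the leg, and
\[
 h = j_0h_1, \qquad h_1 \in \cl J_{w_1}(\widehat B_1).
\]
Let $\mathrm{pr}$ be the projection of $\mathrm{End}(\cl V)$ onto the matrices that are block diagonal for the $Z$-weight spaces $\cl V_\chi$. On these matrices $v_x = v_{w_1}$. We have $\mathrm{pr}(h) = j_0\,\mathrm{pr}(h_1)$, and $\mathrm{pr}(h_1)-1$ has positive valuation for $v_1$. So the regular function $\det(\mathrm{pr}(h)|\cl V_\chi)$ has the same $v_1$-leading term as $\det(j_0|\cl V_\chi)$. By \eqref{eq:factor}, the latter is a rational function of $\eta_L$, of order $\langle\chi,\mu'-\mu\rangle\dim \cl V_\chi$ at $\eta_L=1$. This order must be nonnegative. As $\cl V$ is faithful and self-dual, $\mu = \mu'$, and hence $j_0 \in M(F)$.

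Suppose that $\lambda = v_x(j_0^{-1}-1) \leq 0$. For the $\varpi$-adic valuation, $\mathrm{pr}(h_1)-1 = j_0^{-1}\mathrm{pr}(h)-1$ agrees with $j_0^{-1}-1$ up to terms of order greater than $\lambda$. So one of its Teichm\"uller coefficients in order $\lambda$ lies in $\ov k^\times$. Its valuation for $v_1$ is then at most $\lambda$, a contradiction. Thus $j_0$ lies in the domain of the chart.

Now suppose that $\lambda = \nu_x(\log j_0^{-1})<0$. By \eqref{eq:monomial}, the $\mf m$-component of $\log h_1 = \log(j_0^{-1}h)$ agrees $\varpi$-adically with $\log j_0^{-1}$ up to terms with $\nu_x>\lambda$. Since $\nu_x = \nu_{w_1}$ on $\mf m$, this contradicts $h_1 \in \cl J_{w_1}(\widehat B_1)$ in the same way. So $j_0 \in J_x$. The last claim follows because every translate has the form $j\ov U(\sigma t)$.
\end{proof}

\section{Reductions of tubes}\label{sec:reduction}

In this section, we define the variety $\ms W$ by linear algebra and compare its cohomology with that of the tube. We put $\ov R = R^\circ/R^{\circ\circ}$ and $\ov R{}^+ = R^+/R^{\circ\circ}$.

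\subsection{The linear model}

We regard $\ov k$-vector spaces as functors on perfect $\ov k$-algebras. Put
\[
 \ms L = \prod_{i<0}\ms n_{y,i} \times \bigoplus_{i \geq 0}\ms n_{y,i}, \qquad \ms S = \ms n_{x,0} \times \ms L.
\]
An element of $\breve{\mf n} \otimes \widehat B_1$ with $\nu_y \geq 0$ has a reduction in $\ms L(\ov R)$. Namely, send $[c\,\varpi^{\flat,-i}]e$ to $\ov c\,\ov e$ when $\nu_y(e)=i$, and expand $(1-\eta)^{-1}$ in powers of $\eta^{-1}$. In the same way, $\mathrm{gr}^0\widehat B_1$ maps to $\ov R((\eta^{-1}))$, and we can take constant terms.

Let $\beta$ be the form on $\ms S$ given by the constant term of $\beta_0$ on $\ms L$ minus $\beta_0$ on $\ms n_{x,0}$. We again write $\omega$ for its antisymmetrization. Let $\widetilde{\ms S} = \ms S \times \bb G_a$ be the central extension with cocycle $\beta$. By Lemma \ref{lem:heis}, we have a homomorphism
\[
 \red \colon \cl J_x^\circ \times \cl J_y(\widehat B_1) \to \widetilde{\ms S}(\ov R), \qquad (h,h') \mapsto \bigl((u(h),u(h')),\ \zeta(h')_0 - \zeta(h)\bigr).
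\]
The image of $J_x \times J_y$ is the Heisenberg group $\ms H = (\ms V_x \times \ms V_y) \times k$. Let $J^+$ be the kernel of $J_x \times J_y \to \ms H$.

For $j \in \cl H$, write $\red(j) = \red(j,{}^tj)$. If $j$ lies in $\cl A$ or in $\cl A' = {}^m\cl A$, then $\zeta({}^tj) = \zeta(j)$ lies in $A_1$. So the central coordinate of $\red(j)$ is zero. Thus $\cl A$ and $\cl A'$ map onto subspaces $\ms A,\ms A' \subset \ms S$, and $\beta$ vanishes on each of them.

Let $\ms B \subset \ms S \times \ms S$ consist of the pairs $(c,c')$ such that
\[
 c'_x = \varphi(c_x), \qquad c_y \in \ms L_{\leq 0}, \qquad c'_y \in \ms L_{\geq 0}, \qquad c'_{y,0} = \theta(c_{y,0}).
\]
For two such pairs, we have
\begin{equation}\label{eq:frob}
 \beta(c_1',c_2') = \beta(c_1,c_2)^q.
\end{equation}
The map $\partial \colon \ms B \to \ms S$, $(c,c') \mapsto c-c'$, is a finite \'etale surjection with kernel $\ms V_x \times \ms V_y$. Put
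\[
 \ms C = \ms B \cap (\ms A \times \ms A'), \qquad \ms D = \ms A \cap \ms A', \qquad \ms P = \ms A + \ms A', \qquad \ms V = \partial^{-1}(\ms P)/\ms C.
\]

Consider a monomial $[c]e$ with $\nu_y \geq 0$ for both $v_1$ and $v_q$. Its reduction at $s=1$ is zero if $\nu_y(e)>0$, and its reduction at $s=q$ is zero if $\nu_y(e)<0$. The same holds for scalars. Hence, for $(h_x,h_y) \in \cl X \times \cl Y$,
\begin{equation}\label{eq:redB}
 \red(h_x,h_y) = (c,z), \qquad \red(\varphi(h_x),\theta(h_y)) = (c',z^q), \qquad (c,c') \in \ms B.
\end{equation}
In particular, $\cl C$ maps to $\ms C$.

\begin{prop}\label{prop:linear}
The following statements hold.
\begin{enumerate}
\item Each of $\ms A$ and $\ms A'$ is its own orthogonal complement for $\omega$.
\item The map $\cl D(S) \to \ms D(\ov R)$ is onto, and $\dim \ms A/\ms D = d$.
\item The map $\cl C(S) \to \ms C(\ov R)$ is onto.
\item $\ms V$ is a commutative unipotent group of dimension $d$, possibly disconnected.
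\end{enumerate}
\end{prop}

\begin{proof}
(1) For $e \in \cl E \cap \breve{\mf n}$, let $\ov{te} \in \ms L$ be the leading term of $\Ad(t)e$ for $v_1$. These vectors form a topological basis of $\ms L$. By Lemma \ref{lem:polydisc}, $\ms A$ has a basis $(a_e)$ indexed by the $e$ with $\nu_x(e) \geq 0$. If $\nu_x(e)>0$, then $a_e = (0,\ov{te})$. If $\nu_x(e)=0$, then $a_e$ is $(\ov e,0)$, $(\ov e,\ov{te})$ or $(0,\ov{te})$, according as $\nu_{w_1}(e)$ is positive, zero or negative.

By self-duality, $\omega$ pairs the span of the $\ov{te}$ with $(\nu_x(e),\nu_{w_1}(e)) = (i,j)$ perfectly with the span for $(-i,-j)$, and trivially with the others. The same holds for the $\ov e \in \ms n_{x,0}$. This gives $\ms A^\perp = \ms A$. Replacing $t$ by $tm$ gives the claim for $\ms A'$.

(2) After extension to $\breve L$, everything decomposes according to roots. Write $\alpha(m) = P/P'$, where $P,P' \in O_{\breve F}[\eta_L]$ have constant term $1$ and generate the unit ideal. The $\alpha$-part $\Lambda$ of $\log \cl A$, or of $\ms A$, is a module over $O_{\breve F}[\eta_L]$. So $\Lambda \cap (P/P')\Lambda = P\Lambda$, which gives the surjectivity over $\breve L$. The quotient $\ms A_\alpha/P\ms A_\alpha$ is isomorphic to $\ov k[\eta_L]/P$. Its part at $\eta_L=1$ has dimension $\max(\langle\alpha,\mu\rangle,0)$. The group $\Gal(\breve L/\breve F)$ has order prime to $p$, and it permutes the points over $\eta=1$ simply transitively. Taking invariants proves (2).

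(3) Let $(a'_e)$ be the basis of $\ms A'$ coming from the vectors $\Ad(m)\varphi(e)$. The $e$-th coordinate line of $\cl C$ maps onto the line through $(\epsilon_ea_e,\epsilon'_ea'_e)$, for certain scalars $\epsilon_e$ and $\epsilon_e'$. Recall $i_e$ from \eqref{eq:ie}. If $i_e \leq 0$, the bound at $s=1$ implies the bound at $s=q$, so $\epsilon_e \neq 0$. If $i_e \geq 0$, the converse holds, so $\epsilon'_e \neq 0$. By \eqref{eq:factor}, the $\ms L$-component of $a_e$ is zero or has top degree $i_e$, and the nonzero top terms are linearly independent. The $\ms L$-component of $a'_e$ is zero or homogeneous of degree $i_e$.

Let $(c,c') \in \ms C$. After subtracting an element of the image, $c$ involves only the $a_e$ with $i_e>0$, and $c'$ involves only the $a'_e$ with $i_e \leq 0$. Then $c_y \in \ms L_{\leq0}$ forces $c_y=0$. Hence $c'_y \in \ms L_{>0}$, which forces $c'_y=0$. Finally, $c'_x = \varphi(c_x)$, and the two sides involve disjoint sets of indices $e$. So $(c,c')=0$.

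(4) For large $N$ and $\nu_x(e) \geq N$, the $e$-th line of $\ms C$ is spanned by $(0,a'_e)$, and $a_e' \in \ms L_{>0}$. Let $\ms C_N$ be the sum of these lines. Then $\ms C/\ms C_N$ and $\ms A'/\partial \ms C_N$ have the same finite dimension. Moreover,
\begin{equation}\label{eq:cover}
 \ms B_N = \partial^{-1}(\ms P)/\ms C_N \to \ms P_N = \ms P/\partial \ms C_N
\end{equation}
is finite \'etale of degree $|\ms V_x||\ms V_y|$. So $\dim \ms V = \dim \ms P/\ms A' = d$.
\end{proof}

\begin{defi}
Let $\ms N$ be the space of $(a,a',c,c',z) \in \ms A \times \ms A' \times \ms B \times \bb G_a$ with $(c,z) = (a,0)(a',0)(c',z^q)$ in $\widetilde{\ms S}$. Explicitly,
\begin{equation}\label{eq:Q}
 c-c' = a+a', \qquad z - z^q = Q := \beta(a,a') + \beta(a+a',c').
\end{equation}
The group $\ms C \times \ms D$ acts on $\ms N$ by the formula used for $\cl N$. The \emph{reduction} of the tube is $\ms W = \ms N/(\ms C \times \ms D)$.
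\end{defi}

The map $\ms N \to \ms A \times \ms A'$ is an $\ms H$-torsor, and $\ms W \to \ms V$ is a $k$-torsor. So $\ms W$ is smooth and affine of dimension $d$, and $\ms N \to \ms W$ has a section. The linear model does not depend on $T$. All the linear data are orthogonal direct sums over the orbits $O$ of roots or of weights. The proof above shows that the summand $\ms V_O$ has dimension $d_O$.

\subsection{The specialization map}

For a functor $\ms Y$ as above, let $\ms Y^\natural$ be the $v$-sheaf $S \mapsto \ms Y(\ov R)$. By \eqref{eq:redB}, reducing \eqref{eq:lang} gives a map $\cl N \to \ms N^\natural$. It descends to
\[
 \spe \colon \ov U \to \ms W^\natural.
\]
This map is $\cl S$-equivariant, with $W_E$ acting semilinearly, for the same reason that $\ov U$ is $\cl S$-stable. Let $\ms W^+ \subset \ms W^\natural$ be the open subsheaf $S \mapsto \ms W(\ov R{}^+)$. The \emph{open tube} is $U = \spe^{-1}(\ms W^+)$.

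\begin{prop}\label{prop:open}
The subsheaf $U$ is open in $\cl M$.
\end{prop}

\begin{proof}
Let $g \in \cl M(S)$, and let $\ov s = \Spa(C',C'^+) \to S$ be a geometric point with $g_{\ov s} \in U$. We must find a neighborhood of its image that maps into $U$.

\emph{Step 1: a good lift at $\ov s$.} After enlarging $C'$, lift $g_{\ov s}$ to a point $(a,a',h_x,h_y)$ of $\cl N$. By Proposition \ref{prop:linear} (2) and (3), we may assume that its reduction is a point of $\ms N$ over the image of $C'^+$ in the residue field.

We may also assume that the $\mf m$-components of $\log a$ and $\log a'$ have zero reduction. Indeed, for $u \in \mf m \cap \log \cl A$ we have $\exp u \in \cl D$ and $\exp \varphi^{-1}(u) \in \cl C$. Acting by these elements does not change the reduction in $\ms N$. Elements of the first kind move the $\mf m$-reduction of $a$ to $a'$. Elements of the second kind change the sum of the two $\mf m$-reductions by an arbitrary vector in positive degrees, and by the image of a surjective Lang map in degree zero.

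Now all the coordinates $c_e\varpi^{\flat,-\gamma_e}$ of $a$ and of $m^{-1}a'm$ lie in $C'^+$.

\emph{Step 2: spreading out.} We may replace $S$ by any space with an open map to $S$ through which $\ov s$ factors. Take the ball over $S$ with one coordinate for each element of $C'^+$, and then apply \cite[Lemma 7.18]{Sch17}. So we may assume that $S$ is strictly totally disconnected and that $R^+ \to C'^+$ is onto. Lift the coordinates of $a$ and $m^{-1}a'm$ to $R^+$, preserving their decay, and apply Proposition \ref{prop:lang}. This extends our lift to a point of $\cl N(S)$, which we denote by the same letters. Its image $g_1$ agrees with $g$ at $\ov s$. It lies in $U(S)$ because $\ms N$ is finite over $\ms A \times \ms A'$.

\emph{Step 3: correction.} After shrinking $S$, we have $g \in \cl M^\circ(S)$, and $g_1g^{-1}$ is as close to $1$ as we like for $v_1$ and $v_q$. The big cell gives a local section of the orbit map of the positive loop group onto the Schubert cell. So, for a fixed large $N_0$, there is $\ov f \in G(A_1/(1-\eta)^{N_0})$, arbitrarily close to $1$, such that $g_1\ov fg^{-1}$ is regular at the leg. Since $\varpi$ is invertible in $A_1/(1-\eta)^{N_0}$, we can lift $\log \ov f$ to a small element divisible by a high power of $\varpi$. Its exponential $f$ lifts $\ov f$ and is close to $1$, both $\varpi$-adically and for $v_1$. Put
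\[
 \widetilde h_x = h_x\varphi^{-1}(f), \qquad \widetilde h_y = h_y\cdot g_1\varphi^{-1}(f)g^{-1}, \qquad \widetilde a = h_x\varphi^{-1}(f)f^{-1}h_x^{-1}\cdot a.
\]
The element $g_1\varphi^{-1}(f)g^{-1}$ is regular on the circle $s=q$, because $\theta$ sends it to $g_1fg^{-1}$. The three correction factors are close to $1$. So they lie in $\cl X$, $\cl Y$ and $\cl A$ respectively, and they have trivial reduction. Thus $(\widetilde a,a',\widetilde h_x,\widetilde h_y)$ is a point of $\cl N(S)$ over $g$, and $\spe(g) = \spe(g_1)$. Hence $g \in U(S)$.
\end{proof}

\begin{prop}\label{prop:compare}
The map $R\Gamma_c(U,\Qla)^{J^+} \to R\Gamma(\ov U,\Qla)^{J^+}$ is $\cl S$-equivariantly isomorphic to $R\Gamma_c(\ms W,\Qla) \to R\Gamma(\ms W,\Qla)$.
\end{prop}

\begin{proof}
It is enough to treat coefficients $\Lambda = \bb Z/\ell^N$. Call a map $f$ of small $v$-stacks \emph{acyclic} if $\cl F \to Rf_{v*}f^*\cl F$ is an isomorphism for every \'etale sheaf $\cl F$ of $\Lambda$-modules. The projection $Y \times \bb B \to Y$ along the unit disc is acyclic. Indeed, $\bb B$ is cohomologically smooth \cite[Theorem 24.1]{Sch17} and $R\Gamma_c(\bb B,\Lambda) = \Lambda(-1)[-2]$. Call a $v$-sheaf \emph{contractible} if its identity is $\bb B$-homotopic to a constant map. The sections $0$ and $1$ of $\bb B$ induce the same map on cohomology, so the projection along a contractible sheaf is acyclic. By descent, so is every torsor under a contractible group.

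By Lemma \ref{lem:polydisc}, multiplication by Teichm\"uller lifts in logarithmic coordinates contracts $\cl C \times \cl D$ and the kernel of $\cl A \times \cl A' \to (\ms A \times \ms A')^\natural$. The group $(\ms C \times \ms D)^\natural$ is also contractible. By Proposition \ref{prop:lang}, $\cl N/J^+$ is the pullback of the $\ms H$-torsor $\ms N^\natural$ to $\cl A \times \cl A'$. Therefore all three maps in
\[
 [\ov U/J^+] \leftarrow \cl N/J^+ \to \ms N^\natural \to \ms W^\natural
\]
are acyclic. Hence so is $\spe \colon [\ov U/J^+] \to \ms W^\natural$.

Let $\iota \colon \ms W^+ \to \ms W^\natural$ be the inclusion. Since $\ov U$ is proper and $J^+$ is pro-$p$, the first map of the statement is now identified with
\[
 R\Gamma(\ms W^\natural,\iota_!\Lambda) \to R\Gamma(\ms W^\natural,\Lambda).
\]
On the other hand, $S \mapsto \ms W(R^+)$ is the diamond of a smooth affinoid $\bb W$ over $C^\flat$ with good reduction $\ms W$. Its canonical compactification is $\ov{\bb W} \colon S \mapsto \ms W(R^\circ)$. The map $\ov{\bb W} \to \ms W^\natural$ is a torsor under the kernel of $\ms V(R^\circ) \to \ms V(\ov R)$, which is an open polydisc. So it is acyclic, and the preimage of $\ms W^+$ is $\bb W$. The displayed map is thus $R\Gamma_c(\bb W,\Lambda) \to R\Gamma(\bb W,\Lambda)$. We conclude by Huber's comparison with nearby cycles \cite[Theorems 3.5.13 and 5.7.6]{Hub96}, which are constant for a smooth model.
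\end{proof}

\section{Cohomology of the reductions}\label{sec:cohomology}

In this section, we compute the cohomology of $\ms W$ with its symmetries. Let $\cl L$ be the rank one summand of the direct image of $\Qla$ along $\ms W \to \ms V$ on which $M(F) \cap J_y \subset G_b(F)$ acts by $\psi \circ \zeta$. Put $\Theta = H^d_c(\ms V,\cl L)$.

\subsection{The action of the Heisenberg group}

\begin{prop}\label{prop:gauss}
The map $R\Gamma_c(\ms V,\cl L) \to R\Gamma(\ms V,\cl L)$ is an isomorphism, and both sides are concentrated in degree $d$. As a representation of $J_x \times J_y$, we have $\Theta \cong \kappa_x^\vee \boxtimes \kappa_y$.
\end{prop}

\begin{proof}
Let $e_i = (a_i,a_i',c_i,c_i')$, for $i=1,2$, satisfy the first equation of \eqref{eq:Q}, and put $z = \beta(c_1,c_2)$. Expand $z - z^q$ by \eqref{eq:frob}, and use that $\beta$ vanishes on $\ms A$ and on $\ms A'$. This gives
\begin{equation}\label{eq:polar}
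 Q(e_1+e_2) - Q(e_1) - Q(e_2) = \omega(a_2+a_2',\ a_1'+c_1') + z - z^q.
\end{equation}
The linear form $\omega(-,a_1'+c_1')$ on $\ms P$ factors through $\ms P_N$. It depends only on the class $\ms v \in \ms V(\ov k)$ of $e_1$, and we denote it by $\lambda_{\ms v}$. If $\lambda_{\ms v}=0$, then $a_1'+c_1' = c_1-a_1$ lies in $\ms A \cap \ms A'$ by Proposition \ref{prop:linear} (1). Hence $(c_1,c_1') \in \ms C$ and $\ms v=0$. So $\ms v \mapsto \lambda_{\ms v}$ is injective.

By the K\"unneth formula and a change of variables,
\[
 H_c^*(\ms V,\cl L) \otimes H_c^*(\ms V,\cl L^{-1}) = H_c^*\bigl(\ms V \times \ms V,\ \cl L(\ms v+\ms v') \otimes \cl L(\ms v')^{-1}\bigr).
\]
Project to $\ms v$. On the fiber, pull the sheaf back along the affine space bundle $\ms B_N \to \ms V$. By \eqref{eq:polar}, we get the pullback along \eqref{eq:cover} of the Artin--Schreier sheaf of $\pm\lambda_{\ms v}$. Its cohomology vanishes unless it is trivial on the identity component $\ms B_N^0$. Distinct linear forms give distinct characters of $\pi_1(\ms P_N)$. So triviality occurs for at most
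\[
 \deg(\ms B_N^0 \to \ms P_N) = |\ms V_x||\ms V_y|/|\pi_0(\ms V)|
\]
values of $\ms v$, including $\ms v=0$. Each of these fibers contributes a space of dimension $|\pi_0(\ms V)|$ in degree $2d$.

Thus the tensor product is nonzero, lies in degree $2d$, and has dimension at most $|\ms V_x||\ms V_y|$. As $\ms V$ is affine, both factors lie in degree $d$. Each is a representation of $\ms H$ with nontrivial central character, so each has dimension at least $(|\ms V_x||\ms V_y|)^{1/2}$. Hence both are irreducible. The cup product into $H_c^{2d}(\ms V,\Qla)$ is restriction to the fiber over $\ms v=0$, so it is onto. By Poincar\'e duality, $H_c^d(\ms V,\cl L) \to H^d(\ms V,\cl L)$ is a nonzero map of irreducible representations, and hence an isomorphism.
\end{proof}

The same proof applies to each summand $\ms V_O$. So $\Theta = \bigotimes_O \Theta_O$, where $\Theta_O$ lies in degree $d_O$. By Deligne's theorem, $\Theta_O$ is pure of weight $d_O$.

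\subsection{The actions of $M(F)_x$ and of the Weil group}

The action of $M(F)_x$ on the linear model extends to $M_\ad(F)_x$. By Schur's lemma, there is a character $\chi$ of $M_\ad(F)_x \times W_E$ such that $(\gamma z_\sigma,\gamma,\sigma)$ acts on $\Theta(\frac d2)$ by
\[
 \chi(\gamma,\sigma)\cdot\kappa_x^\vee(\gamma z_\sigma) \otimes \kappa_y(\gamma).
\]
We define $\delta_\mu(\sigma) = \chi(1,\sigma)$.

\begin{prop}\label{prop:character}
We have $\chi(\gamma,\sigma) = \delta_\mu(\sigma)$. The character $\delta_\mu$ is tame and $\delta_\mu^4=1$. If no weight is ramified symmetric, it is given by \eqref{eq:delta}.
\end{prop}

\begin{proof}
Suppose that $\deg\sigma>0$, and let $k'$ be the extension of $k$ of degree $\deg \sigma$. Then $(\gamma z_\sigma,\gamma,\sigma)$ acts as the Frobenius of a $k'$-structure on the linear model. By Lang's theorem, $k'$-points of $\ms V_O$ lift to $k'$-points $(a,a',c,c')$. By the Lefschetz trace formula, the trace on $\Theta_O$ is $(-1)^{d_O}\mf G_O$, where
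\[
 \mf G_O = \sum_{\ms v \in \ms V_O(k')} \psi\bigl(\pm\tr_{k'/k} Q(\ms v)\bigr)
\]
for a fixed sign. This is the Gauss sum of a quadratic form on an $\bb F_p$-vector space. So it is zero or lies in $\mu_4 \cdot p^{\bb Z/2}$.

\emph{Case 1: no weight is ramified symmetric.} Decompose $\chi = \prod \chi_O$ over the orbits of weights. If $O$ is asymmetric, then $\ms V_O$ is a product of two groups and $Q$ is a bi-additive pairing between them. So $\mf G_O>0$. As $d_O$ is even, \eqref{eq:unitary} and purity give $\chi_O=1$.

If $O$ is symmetric, put $q_O = q^{f_O/2}$. The norm one subgroup of $k_O^\times$ has order $q_O+1$. Through Teichm\"uller lifts, it acts $F$-linearly on $\mf n_O$, commutes with $M$, and preserves $\beta_0$ and the valuations. So it acts on $\ms V_O(k')$, preserves the summands of $\mf G_O$, and is free away from $0$. Hence
\[
 \mf G_O \equiv 1 \pmod{q_O+1}.
\]
The power $|\mf G_O|^2$ of $p$ is then congruent to $1$ modulo $q_O+1$, so it is a power of $q_O^2$. Since $q_O+1 \geq 3$, the congruence gives $\mf G_O \in (-q_O)^{\bb Z}$.

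By \eqref{eq:unitary}, the number $\chi_O(\gamma,\sigma)q^{\deg(\sigma)d_O/2}$ therefore lies in $\epsilon_O(-q_O)^{\bb Z}$, for a sign $\epsilon_O$ that does not depend on $(\gamma,\sigma)$. Multiplicativity forces $\epsilon_O=1$. By purity, the number equals $(-q_O)^{\deg(\sigma)d_O/f_O}$. Elements of positive degree generate the group, so all the claims follow.

\emph{Case 2: $p \neq 2$.} The character of the Weil representation takes values in $\mu_4 \cdot p^{\bb Z/2}$ (see \cite{Tho08}). With purity, this gives $\chi^4=1$. So $\delta_\mu$ is tame, and $\chi(-,1)$ is trivial on topologically $p$-unipotent elements.

By the proof of \cite[Lemma 3.5]{FKS23}, it remains to show $\chi(\gamma,1)=1$ when $\gamma$ has finite order prime to $p$ and lies in a tame maximal torus whose apartment contains $x$. We may take this torus to be $T_\ad$, and we decompose over the orbits $O$ of roots. If $\alpha(\gamma)=1$ on $O$, then $\gamma$ acts trivially on $\Theta_O$. Otherwise $\gamma$ fixes only the origin of $\ms V_O$, and it acts trivially on the fiber of $\cl L$ there. By the fixed point formula \cite[Theorem 3.2]{DL76}, its trace on $\Theta_O$ is then $(-1)^{d_O}$. Hence
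\[
 \tr(\gamma \mid \Theta) = (-1)^{d(\gamma)}|\ms V_x^\gamma|^{1/2}|\ms V_y^\gamma|^{1/2},
\]
and Lemma \ref{lem:signs} gives $\chi(\gamma,1)=1$. Since $p=2$ falls under Case 1, the proof is complete.
\end{proof}

\section{Summary and proof of the main theorems}\label{sec:summary}

In this section, we assemble the properties of the tubes. Theorem \ref{thm:tube} is the combination of Propositions \ref{prop:proper}, \ref{prop:open}, \ref{prop:compare}, \ref{prop:gauss} and \ref{prop:character}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R\Gamma_c(\cl M,\IC)$ be the colimit of the compactly supported cohomology over finite levels and quasicompact open subsets. By \cite[IX.3]{FS} (see also \cite[Section 2.3]{Tak26b}), $i_b^*T_{-\mu}i_{1!}(\pi)$ is the complex of derived $K$-coinvariants of $R\Gamma_c(\cl M,\IC) \otimes \kappa_x \otimes \rho$.

Let $K^1$ be the maximal compact subgroup of $K$. The valuations of the $F$-rational characters of $G$ divide $\cl M$ into open and closed pieces, which $K/K^1$ permutes freely. So there are no higher coinvariants, and
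\[
 \Pi := H^0(i_b^*T_{-\mu}i_{1!}(\pi)) = \bigl(H^0_c(\cl M,\IC) \otimes \kappa_x \otimes \rho\bigr)_K.
\]
The same formula for the group $M$ shows that $\xi_{\rho,\mu}(\sigma)$ is the scalar $\rho(z_\sigma)$.

Choose a CM point for each $\mu$ in a set of representatives of $\Omega/W_{E_0}$. By Proposition \ref{prop:disjoint}, the resulting closed tubes and their distinct translates under $K \times K_b \times W_{E_0}$ are pairwise disjoint. Only finitely many of them meet each piece of $\cl M$. They lie in $\cl M^\circ$, where $\IC = \Qla(\frac d2)[d]$. Extend by zero from the open tubes, restrict to the closed tubes, and project to $\Theta$. This gives equivariant maps
\[
 \bigoplus_\mu \cInd_{\cl S}^{K \times K_b \times W_{E_0}}\Theta(\tfrac d2) \to H^0_c(\cl M,\IC) \to \bigoplus_\mu \cInd_{\cl S}^{K \times K_b \times W_{E_0}}\Theta(\tfrac d2).
\]
Their composite is an isomorphism by Theorem \ref{thm:tube}.

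The projection $\cl S \to K_b \times W_{E_\mu}$ is onto with kernel $J_x$. By Propositions \ref{prop:gauss} and \ref{prop:character},
\[
 \bigl(\Theta(\tfrac d2) \otimes \kappa_x \otimes \rho\bigr)_{J_x} \cong (\kappa_y \otimes \rho) \boxtimes \xi_{\rho,\mu}\delta_\mu.
\]
Put $\Xi = \bigoplus_\mu \Ind_{W_{E_\mu}}^{W_{E_0}}(\xi_{\rho,\mu}\delta_\mu)$. Taking $K$-coinvariants, we find that $(\kappa_y \otimes \rho) \boxtimes \Xi$ is a direct summand of $\Pi$ as a representation of $K_b \times W_{E_0}$. Frobenius reciprocity gives maps
\[
 \pi_b \boxtimes \Xi \to \Pi \to \Ind_{K_b}^{G_b(F)}(\kappa_y \otimes \rho) \boxtimes \Xi.
\]
Since $\pi_b$ is irreducible, it is admissible, and so the smooth induction equals $\pi_b$ by \cite{Bus90}. By Schur's lemma, the composite is given by an endomorphism of $\Xi$. Restricting to $\kappa_y \otimes \rho$ shows that this endomorphism is the identity. So $\pi_b \boxtimes \Xi$ is a direct summand of $\Pi$.

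Finally, every class in $B(Z)$ is the image of some $\mu \in X_*(Z)$, so for every $b$ we can choose $\{\mu\}$ with $\Xi \neq 0$. Hecke operators commute with excursion operators \cite[Chapter IX]{FS}. Hence $\varphi_\pi^\FS = \varphi_{\pi_b}^\FS$.
\end{proof}

\end{document}
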